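\documentclass[12pt,letterpaper]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\def\eps{\varepsilon}

\title{Steiner Triple Systems and Latin Squares\\ with Forbidden Triples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $H$ be a $3$-uniform hypergraph on $n\equiv 1,3\pmod 6$ vertices. We prove that, for large $n$, if every pair of vertices lies in at least $3n/4$ edges, then $H$ contains a Steiner triple system. This confirms a conjecture of Lee and is best possible up to an additive constant. We also determine the best constant in H\"aggkvist's problem on avoiding arrays by Latin squares: for large $n$, every $(m,m,m)$-array of order $n$ is avoidable if $m<n/4$, and this fails for every $m>n/4$. Both results rest on a fractional decomposition theorem, whose sharp threshold is $2n/3$.
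\end{abstract}

\section{Introduction}\label{intro}

Our graphs and hypergraphs are finite and have no repeated edges. We write $[n]=\{1,\dots,n\}$, denote the maximum degree of a graph $G$ by $\Delta(G)$, and often identify $G$ with its edge set.

A \emph{Steiner triple system} of order $n$ is a family of triples of an $n$-set that covers each pair exactly once. Kirkman \cite{Kir} showed in 1847 that one exists precisely when $n\equiv1,3\pmod 6$. Such a system is a two-dimensional analogue of a perfect matching, so one may ask for the corresponding analogue of Dirac's theorem. For a $3$-uniform hypergraph $H$, let $\delta_2(H)$ be the \emph{minimum codegree}, that is, the least number of edges containing a pair of vertices. How large must $\delta_2(H)$ be to force a Steiner triple system on $V(H)$ inside $H$?

Lee \cite{Lee} proved that $\delta_2(H)\ge(0.879\ldots+o(1))n$ is enough, by reducing the question to a fractional one. Zheng \cite{Zhe} then improved the fractional estimate and obtained the best bound that we know of.

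\begin{thm}\textup{\cite{Lee,Zhe}}\label{LZthm}
Let $n\equiv1,3\pmod 6$ be sufficiently large. Every $3$-uniform hypergraph $H$ on $n$ vertices with $\delta_2(H)\ge0.858n$ contains a Steiner triple system of order $n$.
\end{thm}

Lee also found a parity obstruction at codegree $3n/4-O(1)$ and conjectured that it gives the right constant.

\begin{conj}\textup{\cite{Lee}}\label{Lconj}
In Theorem \ref{LZthm}, the bound $0.858n$ can be replaced by $(3/4+o(1))n$.
\end{conj}

A related conjecture of Nash-Williams, on triangle decompositions of graphs of large minimum degree, was recently proved by Delcourt and Postle \cite{DP}. There, every triangle of the graph may be used. In Conjecture \ref{Lconj} the usable triples form an arbitrary family of large codegree.

The same question for Latin squares is older. An \emph{$(m,m,m)$-array} of order $n$ is an $n\times n$ array in which each cell holds at most $m$ symbols from $[n]$, and each symbol appears at most $m$ times in any row or column. It is \emph{avoidable} if some Latin square on $[n]$ has, in every cell, a symbol that the array does not list in that cell. In 1989, H\"aggkvist \cite{Hag} conjectured that this is always so when $m$ is at most a small constant times $n$. Andr\'en, Casselgren and \"Ohman \cite{ACO} settled the last open case, that of odd order.

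\begin{thm}\textup{\cite{ACO}}\label{ACOthm}
There is $c>0$ such that every $(m,m,m)$-array of order $n$ with $m\le cn$ is avoidable.
\end{thm}

The constant given by their proof is very small. An example of Pebody (see \cite{CO}) shows that $c\le1/3$, and $1/3$ has been suggested as the true value.

In this paper we solve both problems for large $n$. Our first theorem proves Conjecture \ref{Lconj} without the error term.

\begin{thm}\label{STSthm}
There is $n_0$ such that the following holds for all $n\ge n_0$ with $n\equiv1,3\pmod 6$. Every $3$-uniform hypergraph $H$ on $n$ vertices with $\delta_2(H)\ge3n/4$ contains a Steiner triple system of order $n$.
\end{thm}

The second shows that, for large orders, the best constant in Theorem \ref{ACOthm} is $1/4$. It gives the exact threshold whenever $4\nmid n$.

\begin{thm}\label{LSthm}
There is $n_0$ such that, for all $n\ge n_0$, every $(m,m,m)$-array of order $n$ with $m<n/4$ is avoidable. Moreover, for all integers $n\ge1$ and $m>n/4$, some $(m,m,m)$-array of order $n$ is not avoidable.
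\end{thm}

Theorem \ref{STSthm} and the first part of Theorem \ref{LSthm} are proved in Section \ref{mainsect}. We give the constructions here. The first is Lee's, and the second adapts it to Latin squares. For $a,b\in\mathbb F_2^2$ put $\zeta(a)=(1+a_1)(1+a_2)$ and $\langle a,b\rangle=a_1b_2+a_2b_1$. Thus $\zeta(a)=1$ exactly when $a=0$, and $\langle a,b\rangle=1$ exactly when $a,b$ are distinct and non-zero. Expanding, we get
\begin{equation}\label{parity}
\zeta(a+b+c)=\zeta(a)+\zeta(b)+\zeta(c)+\langle a,b\rangle+\langle a,c\rangle+\langle b,c\rangle
\end{equation}
in $\mathbb F_2$.

Let $n\ge19$ with $n\equiv1,3\pmod6$, and let $k$ be the odd integer in $[\frac n4-\frac12,\frac n4+\frac32)$. Give each non-zero label in $\mathbb F_2^2$ to $k$ vertices, and the label $0$ to the other $n-3k$ vertices. Let $H$ consist of the triples whose labels have non-zero sum. No label is used more than $n/4+3/2$ times, so $\delta_2(H)>3n/4-4$. By (\ref{parity}), the number of zero-sum triples in any Steiner triple system is congruent modulo $2$ to $\frac{n-1}2(n-3k)+3k^2$, which is odd. Hence $H$ contains no such system, and Theorem \ref{STSthm} is within $4$ of the truth.

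For Latin squares, take maps $f_1,f_2,f_3:[n]\to\mathbb F_2^2$ and list the symbol $k$ in the cell $(i,j)$ whenever $f_1(i)+f_2(j)+f_3(k)=0$. Let $F_t$ be the sum of the values of $f_t$, and let $Z_t$ be its number of zeros. By (\ref{parity}), the number of cells in which a Latin square uses a listed symbol is congruent modulo $2$ to
\begin{equation}\label{parity2}
n(Z_1+Z_2+Z_3)+\langle F_1,F_2\rangle+\langle F_1,F_3\rangle+\langle F_2,F_3\rangle .
\end{equation}
There is a map $f$ with non-zero sum that takes each value at most $\lfloor n/4\rfloor+1$ times. Indeed, first use each value $\lfloor n/4\rfloor$ times. If $4\nmid n$, add distinct values with non-zero sum, and if $4\mid n$, alter one value. Let $\sigma$ be a linear map that permutes the three non-zero vectors cyclically. The choices $(f,f,f)$ and $(f,\sigma f,\sigma^2f)$ for $(f_1,f_2,f_3)$ give different parities in (\ref{parity2}), so one of the two arrays is not avoidable. This proves the second part of Theorem \ref{LSthm}.

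Our main tool is a fractional result, proved in Section \ref{fracsect}. Let $H$ be a set of triangles of a graph $G$. A \emph{fractional decomposition of $G$ in $H$} is a function $p:H\to[0,\infty)$ such that the triangles through each edge of $G$ have total weight $1$. A tripartite graph is \emph{balanced} if each vertex has equally many neighbours in the two parts that do not contain it.

\begin{thm}\label{fracthm}
Let $G$ be a balanced tripartite graph whose parts have size $n$, and let $H$ be a set of triangles of $G$. If every edge of $G$ lies in at least $2n/3$ members of $H$, then $G$ has a fractional decomposition in $H$.
\end{thm}

\begin{cor}\label{fraccor}
The same conclusion holds if $G$ is any graph on $n$ vertices and every edge of $G$ lies in at least $2n/3$ members of $H$.
\end{cor}

To deduce the corollary, pass to the vertex set $V(G)\times[3]$ and replace each edge and each member of $H$ by its six lifts with distinct second coordinates. Apply Theorem \ref{fracthm}, and give each member of $H$ the average weight of its lifts.

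The bound in Corollary \ref{fraccor} cannot be lowered to $2n/3-2$. Split the vertices of $K_n$ into three equal classes and let $H$ consist of the triples that miss a class. Then $\delta_2(H)=2n/3-2$. Each member of $H$ contains one of the $n(n-3)/6$ pairs inside the classes, whereas a fractional decomposition has total weight $n(n-1)/6$.

The proof of Theorem \ref{fracthm} uses LP duality, as does the work of Liu, Pikhurko and Sousa \cite{LPS} on monochromatic clique decompositions, which builds on an argument of Krivelevich \cite{Kri}. They use complementary slackness to find edges $xy$ of weight zero in an optimal fractional triangle cover. Each triangle $xyz$ on such a \emph{parent} is paid for entirely by its \emph{children} $xz$ and $yz$, and they keep track of where the children fall. We shift a dual solution by vertex potentials until it becomes a cover of a similar kind. A suitable convex choice of the potentials yields a weighted family of parents whose children are spread evenly enough to give the sharp bound. The proof of Delcourt and Postle \cite{DP} also starts from the dual problem, through Farkas' lemma.

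To pass to exact decompositions we use iterative absorption \cite{BKLO,Min}, as Lee did. The gap between $2/3$ and $3/4$ is what allows us to dispense with error terms.

\section{Proof of Theorem \ref{fracthm}}\label{fracsect}

We begin with the inequality that will bound the load on a child.

\begin{lm}\label{ineq}
If $\alpha,\beta,\sigma,\tau\ge0$ and $\alpha+\sigma>0$, then
\[
\frac{\alpha(\alpha^2+\beta^2)}{\alpha^3+\beta^3+\sigma^3}+\frac{\sigma(\sigma^2+\tau^2)}{\alpha^3+\tau^3+\sigma^3}\le\frac43 .
\]
\end{lm}

\begin{proof}
Put $c(p)=2p^3/(1+3p^2)$. For $p>0$, the AM--GM inequality applied to $p\beta^3$, $p\beta^3$ and $\alpha^3/p^2$ gives
\[
\alpha^3+\alpha\beta^2\le\alpha^3+\frac{2p}3\beta^3+\frac{\alpha^3}{3p^2}=\frac{2p}3\left(\beta^3+\frac{\alpha^3}{c(p)}\right).
\]
So the first fraction in the lemma is at most $2p/3$ whenever $c(p)\ge\alpha^3/(\alpha^3+\sigma^3)$. This remains true for $p=0$, since then $\alpha=0$. Likewise, the second fraction is at most $2q/3$ whenever $c(q)\ge\sigma^3/(\alpha^3+\sigma^3)$.

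As $c(0)=0$ and $c(2)>1$, there is $p\in[0,2)$ with $c(p)=\alpha^3/(\alpha^3+\sigma^3)$. Let $q=2-p$. Using $p^2+q^2=4-2pq$ and $p^3+q^3=8-6pq$, we find that
\[
c(p)+c(q)-1=\frac{3(1-pq)^2}{(1+3p^2)(1+3q^2)}\ge0 .
\]
Hence both bounds apply, and their sum is $2(p+q)/3=4/3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fracthm}]
Let $V_1,V_2,V_3$ be the parts of $G$. For a function $u$ on the edges and a subgraph $F$, write $u(F)=\sum_{e\in F}u(e)$. By Farkas' lemma, it is enough to take $u:E(G)\to\mathbb R$ with $u(T)\le0$ for all $T\in H$ and to prove that $u(G)\le0$.

Introduce a real variable $\psi(v,j)$ for each vertex $v$ and each $j\in[3]$ with $v\notin V_j$. Let $\phi(v)$ be the sum of the two variables at $v$. For an edge $xy$ with $x\in V_i$ and $y\in V_j$, let
\[
r(xy)=\psi(x,j)+\psi(y,i)-u(xy).
\]
Summing over the edges of a triangle gives
\begin{equation}\label{cover}
r(xy)+r(xz)+r(yz)\ge\phi(x)+\phi(y)+\phi(z)\qquad\mbox{for all }xyz\in H.
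\end{equation}
Since $G$ is balanced, summing over all edges gives
\begin{equation}\label{total}
u(G)=\sum_vd(v)\phi(v)-r(G),
\end{equation}
where $d(v)\le n$ is the number of neighbours of $v$ in either of the other parts.

Call $\psi$ \emph{feasible} if $\phi\ge0$ and $r\ge0$. The vectors $\phi$ that arise from feasible $\psi$ form a non-empty polyhedron, so we can fix a feasible $\psi$ that minimises $\sum_v\phi(v)^{4/3}$. Put $a_v=\phi(v)^{1/3}$. By first-order optimality, $\psi$ also minimises the linear function $\sum_va_v\phi'(v)$ over all feasible $\psi'$, where $\phi'$ corresponds to $\psi'$. By LP duality and complementary slackness, there are numbers $\pi(e)\ge0$ and $\lambda(v)\ge0$ with $\pi(e)r(e)=0$, $\lambda(v)\phi(v)=0$ and
\[
a_v=\lambda(v)+\sum_{w\in V_j}\pi(vw)\qquad\mbox{whenever }v\notin V_j .
\]
Here $\pi$ is taken to be $0$ on non-edges. If $\phi(v)=0$, then $a_v=0$, which forces $\lambda(v)=0$. Thus $\lambda$ vanishes everywhere, and
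\begin{equation}\label{marginal}
\sum_{w\in V_j}\pi(vw)=a_v\qquad\mbox{whenever }v\notin V_j .
\end{equation}

Call an edge $xy$ a \emph{parent} if $\pi(xy)>0$. A parent has $r(xy)=0$ and $a_x,a_y>0$. So, by (\ref{cover}), for each parent $xy$ and each $z$ with $xyz\in H$ we have
\begin{equation}\label{children}
\frac{\pi(xy)(a_x^2+a_y^2)}{a_x^3+a_y^3+a_z^3}\,\big(r(xz)+r(yz)\big)\ge\pi(xy)(a_x^2+a_y^2).
\end{equation}
Add up all these inequalities. Each parent has at least $2n/3$ choices of $z$, so by (\ref{marginal}) the right-hand sides sum to at least
\[
\frac{2n}3\sum_{xy\in G}\pi(xy)(a_x^2+a_y^2)=\frac{2n}3\sum_v2a_v^3=\frac{4n}3\sum_v\phi(v).
\]

Now fix an edge $xz$ and let $V_j$ be the part containing neither of its ends. The term $r(xz)$ occurs in (\ref{children}) only for parents $xy$ and $zy$ with $y\in V_j$. If $a_x=a_z=0$, there are no such parents. Otherwise the total coefficient of $r(xz)$ is at most
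\[
\sum_{y\in V_j}\pi(xy)\frac{a_x^2+a_y^2}{a_x^3+a_y^3+a_z^3}+\sum_{y\in V_j}\pi(zy)\frac{a_z^2+a_y^2}{a_x^3+a_y^3+a_z^3}.
\]
By (\ref{marginal}), the first sum is at most $a_x$ times its largest fraction, and the second is at most $a_z$ times its largest fraction. Lemma \ref{ineq} therefore bounds the coefficient by $4/3$. As $r\ge0$, we conclude that $r(G)\ge n\sum_v\phi(v)$. Since $\phi\ge0$, it follows from (\ref{total}) that $u(G)\le0$.
\end{proof}

\section{Proof of Theorems \ref{STSthm} and \ref{LSthm}}\label{mainsect}

We treat the two theorems together. For a finite set $I$, let $K(I)$ be the complete graph on $I$ in the \emph{Steiner case}, and the complete tripartite graph with parts $I\times\{1\}$, $I\times\{2\}$, $I\times\{3\}$ in the \emph{Latin case}. The \emph{index} of the vertex $i$, or $(i,t)$, is $i$. In the Steiner case we call a graph \emph{balanced} if all its degrees are even, and in the Latin case the word keeps its earlier meaning. In both cases, deleting the edges of a triangle preserves balance.

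A set $H$ of triangles of $K([n])$ is fixed throughout, and its members are called \emph{allowed}. A \emph{packing} of a graph is a set of edge-disjoint allowed triangles in it, and the \emph{leave} is the graph of uncovered edges. An \emph{apex} of an edge $xy$ is a vertex $z$ with $xyz\in H$. Distinct apexes of an edge have distinct indices, and we say that an apex is \emph{in} a set $U\subseteq[n]$ if its index is.

A Latin square is a triangle decomposition of $K([n])$ in the Latin case, the three parts being the rows, columns and symbols. So our task is to find a packing of $K([n])$ with empty leave, for large $n$, under the following assumption.

\begin{itemize}
\item[$(*)$] In the Steiner case, $n\equiv1,3\pmod6$ and each edge has at least $3n/4$ apexes. In the Latin case, each edge has more than $3n/4$ apexes.
\end{itemize}

We quote two results. The first is a special case of a theorem of Ehard, Glock and Joos.

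\begin{thm}\label{EGJthm}\textup{\cite[Theorem 1.2]{EGJ}}
Let $\theta=1/900$ and let $D$ be sufficiently large. Let $\mathcal F$ be a $3$-uniform hypergraph with maximum degree at most $D$, maximum codegree at most $D^{1/2}$, and at most $\exp(D^{\theta^2})$ edges. Suppose that we are given at most $\exp(D^{\theta^2})$ subsets of $E(\mathcal F)$, each of size at least $D^{3/2}$. Then $\mathcal F$ has a matching that contains $(1\pm D^{-\theta})|S|/D$ edges of each given set $S$.
\end{thm}

The second concerns almost complete graphs and makes no reference to $H$. See \cite{BKLO} for the Steiner case and \cite{BKLOT,BD} for the Latin case. Both cases are also contained in \cite[Section 2]{Kee}.

\begin{thm}\label{densethm}
There are $c>0$ and $w_0$ such that the following holds whenever $|W|\ge w_0$. Let $G\subseteq K(W)$ be balanced, with $3\mid e(G)$ and $\Delta(K(W)-G)\le c|W|$. Then $G$ can be decomposed into triangles.
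\end{thm}

Our first lemma rounds the fractional decompositions of Section \ref{fracsect}.

\begin{lm}\label{approx}
Let $\eps,\gamma>0$ and let $N=|I|$ be sufficiently large. Let $G\subseteq K(I)$, and in the Latin case assume that $G$ is balanced. If each edge of $G$ lies in at least $(2/3+\eps)N$ allowed triangles of $G$, then $G$ has a packing whose leave has maximum degree at most $\gamma N$.
\end{lm}

\begin{proof}
Let $k=\lfloor\eps N\rfloor$. We choose fractional decompositions $p_1,\dots,p_k$ of $G$ in turn. When choosing $p_j$, we use only the allowed triangles $T$ with $p_1(T)+\dots+p_{j-1}(T)<1$. This excludes fewer than $k$ triangles at each edge, so $p_j$ exists by Theorem \ref{fracthm} or Corollary \ref{fraccor}. The average $p$ of $p_1,\dots,p_k$ is a fractional decomposition with all weights at most $2/k$.

Keep each allowed triangle $T$ of $G$ independently with probability $\sqrt N\,p(T)$. By Chernoff's bound, there is an outcome in which each edge lies in $\sqrt N\pm N^{1/3}$ kept triangles. These triangles form a $3$-uniform hypergraph on $E(G)$ with codegrees at most $1$. Put $D=\sqrt N+N^{1/3}$. A non-isolated vertex $v$ of $G$ has degree at least $2N/3$, and it lies in $(1+o(1))\deg_G(v)D/2\ge D^{3/2}$ kept triangles. Applying Theorem \ref{EGJthm} to these sets of triangles, we obtain a packing that covers $(1+o(1))\deg_G(v)$ edges at each vertex $v$.
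\end{proof}

Next we move the uncovered edges into a smaller set. This follows the cover-down step of \cite{BKLO,Min}.

\begin{lm}\label{coverdown}
Let $\eps>0$ and $\mu=\min\{\eps/100,10^{-3}\}$, and let $N=|I|$ be sufficiently large. Let $U'\subseteq U\subseteq I$ satisfy $\mu N/2\le|U|\le\mu N$ and $|U'|\le\mu|U|$. Suppose that each edge of $K(I)$ has at least $(2/3+\eps)N$ apexes in $I$ and at least $2|U|/3$ apexes in $U$. Let $G$ be a balanced graph with
\[
K(U)\subseteq G\subseteq K(I)\quad\mbox{and}\quad\Delta(K(I)-G)\le\mu^2N .
\]
Then $G$ has a packing whose leave $G'$ satisfies
\[
K(U')\subseteq G'\subseteq K(U)\quad\mbox{and}\quad\Delta(K(U)-G')\le\mu^2|U| .
\]
\end{lm}

\begin{proof}
Put $\rho=\mu^4$, $\gamma=\rho^3$ and $s=\rho|U|$. Call a vertex \emph{outer} if its index is in $I\setminus U$, and \emph{inner} if its index is in $U$.

We first reserve some edges. For $i\in I\setminus U$, say that $j\in U$ is \emph{available} to $i$ if $G$ contains all edges of $K(I)$ between the indices $i$ and $j$. At most $3\mu^2N\le6\mu|U|$ elements of $U$ are not available to $i$. Form $X_i\subseteq U$ by taking each available element with probability $\rho$, all choices being independent. By Chernoff's bound, we may assume the following for all $i,i'\in I\setminus U$.
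\begin{itemize}
\item[(a)] We have $|X_i|\le1.01s$, and $|X_i\cap X_{i'}|\le2\rho s$ if $i\ne i'$. Each element of $U$ lies in at most $2\rho N$ of the sets $X_i$.
\item[(b)] Each edge of $K(I)$ has at least $0.65s$ apexes in $X_i\setminus U'$.
\item[(c)] Each edge of $K(I)$ has at least $\rho s/2$ apexes in $X_i\cap X_{i'}$.
\end{itemize}
Let $R\subseteq G$ consist of all edges of $K(I)$ that join an index $i\in I\setminus U$ to an index in $X_i$. By (a), $\Delta(R)\le4\rho N$.

Let $G_1=G-R-K(U)$. In the Latin case $R$ and $K(U)$ are balanced, and hence so is $G_1$. Since $\Delta(K(I)-G_1)\le4\mu N$, each edge of $G_1$ lies in at least $(2/3+\eps/2)N$ allowed triangles of $G_1$. By Lemma \ref{approx}, $G_1$ has a packing whose leave $L$ has $\Delta(L)\le\gamma N$.

Take the edges of $L$ with two outer ends one at a time, and cover each by an allowed triangle with two unused edges of $R$. By (c) there are at least $\rho s/2$ candidates. At most $2\gamma N<\rho s/2$ of them are blocked by earlier choices, so this is always possible.

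For an outer vertex $v$, let $S_v$ be the set of vertices now joined to $v$ by an uncovered edge of $G$. It consists of inner vertices, and it arises from the $R$-neighbourhood of $v$ by deleting at most $\gamma N$ vertices and adding at most $\gamma N$ vertices. The graph of uncovered edges is balanced. So in the Steiner case $|S_v|$ is even and at most $1.02s$, while in the Latin case $S_v$ meets two parts in sets of the same size, which is at most $1.02s$. Let $F_v$ be the graph on $S_v$ whose edges are the pairs $xy\notin K(U')$ with $vxy\in H$. By (b), its minimum degree is at least $0.64s$. By Dirac's theorem or Hall's theorem, every spanning subgraph of $F_v$ of minimum degree at least $0.51s$ has a perfect matching.

We claim that the graphs $F_v$ have pairwise edge-disjoint perfect matchings $M_v$. Process the outer vertices in any order. At the turn of $v$, stop if the earlier matchings induce on $S_v$ a graph of maximum degree greater than $s/20$. Otherwise the unused edges of $F_v$ contain $\lceil s/20\rceil$ edge-disjoint perfect matchings, and we let $M_v$ be one of these, chosen uniformly at random. Whatever the history, a given edge is put into $M_v$ with probability at most $20/s$.

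Fix an inner vertex $x$ and an outer vertex $w$, and let $Y$ count the vertices $v\ne w$ for which $M_v$ joins $x$ to $S_w$. The vertex $x$ lies in at most $4\rho N+\gamma N\le5\rho N$ sets $S_v$. At most two vertices $v\ne w$ have the same index as $w$. For every other $v\ne w$, (a) gives $|S_v\cap S_w|\le4\rho s+2\gamma N\le5\rho s$, so $v$ contributes to $Y$ with conditional probability at most $100\rho$. Thus $Y-2$ is stochastically dominated by a binomial variable of mean at most $500\rho^2N\le s/100$, and $Y>s/20$ has probability $e^{-\Omega(N)}$. By the union bound over $x$ and $w$, with positive probability the process never stops early. This proves the claim.

Add to the packing all triangles $vxy$ with $xy\in M_v$. Now every edge of $G$ outside $K(U)$ is covered, and no edge of $K(U')$ is. At each inner vertex we have used at most $5\rho N\le\mu^2|U|$ edges of $K(U)$.
\end{proof}

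Iterating Lemma \ref{coverdown} confines the leave to a set of bounded size that is known in advance.

\begin{lm}\label{vortex}
Let $\eps$ and $\mu$ be as in Lemma \ref{coverdown}. There is $N_1=N_1(\eps)$ such that the following holds if $n\ge N_1$ and each edge of $K([n])$ has at least $(2/3+2\eps)n$ apexes. There are sets $U\subseteq U_1\subseteq[n]$, with $|U_1|\le\mu n$ and with $|U|$ odd and less than $N_1$, such that every balanced graph $G$ with
\[
K(U_1)\subseteq G\subseteq K([n])\quad\mbox{and}\quad\Delta(K([n])-G)\le\mu^2n
\]
has a packing whose leave lies in $K(U)$.
\end{lm}

\begin{proof}
Let $N_1$ be large and put $U_0=[n]$. While $|U_i|\ge N_1$, let $k$ be the largest odd integer not exceeding $\mu|U_i|$, and choose a $k$-subset $U_{i+1}$ of $U_i$ as follows. For every edge of $K(U_i)$, the proportion of $U_{i+1}$ taken up by indices of its apexes should be at least the corresponding proportion of $U_i$ minus $k^{-1/3}$. By Hoeffding's inequality, a random $k$-subset fails with probability at most $3|U_i|^2\exp(-2k^{1/3})<1$, so such a choice exists. Let $U=U_\ell$ be the last set obtained, and put $U_{\ell+1}=\emptyset$.

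The losses add up to at most $2(\mu N_1/2)^{-1/3}\le\eps$. So for $0\le i<\ell$ the apex conditions of Lemma \ref{coverdown} hold with $(I,U,U')=(U_i,U_{i+1},U_{i+2})$. Apply that lemma for $i=0,\dots,\ell-1$ in turn, starting with $G$. Each leave is balanced and satisfies the hypotheses of the next application.
\end{proof}

The last lemma lets us use a triangle that is not allowed. It is built from the octahedron, a standard trade in design theory, and it is the only place where the constant $3/4$ is needed.

\begin{lm}\label{absorber}
Assume $(*)$ and let $n$ be large. Let $T$ be a triangle of $K([n])$, and let $B\subseteq[n]$ be a set of size at most $n/5$ that contains the indices of $T$. Then there is a graph $A\subseteq K([n])$ with at most $18$ edges, each having an end with index outside $B$, such that both $A$ and $A\cup T$ can be decomposed into allowed triangles.
\end{lm}

\begin{proof}
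Let $T=xyz$. We choose five vertices in turn, with distinct indices outside $B$:
\begin{itemize}
\item an apex $x'$ of $yz$;
\item a common apex $y'$ of $xz$ and $x'z$;
\item a common apex $z'$ of $xy$, $x'y$ and $xy'$;
\item an apex $x''$ of $y'z'$;
\item a common apex $y''$ of $x'z'$ and $x''z'$.
\end{itemize}
Each step involves at most three edges, which in the Latin case run between the same two parts. By $(*)$ they have at least $n/4$ common apexes, so the choices can be made.

If $x'y'z'\in H$, let $A$ be the union of $x'y'z$, $x'yz'$ and $xy'z'$. Then $A\cup T$ decomposes into $x'yz$, $xy'z$, $xyz'$ and $x'y'z'$, and we are done.

Suppose that $x'y'z'\notin H$. We claim that the four edges $x'y'$, $x''y'$, $x'y''$, $x''y''$ have a common apex $z^*\notin\{x,y\}$. In the Latin case, each of them rules out fewer than $n/4$ vertices of the part containing $z$. In the Steiner case, each rules out at most $n/4-2$ vertices besides its own ends, so at least $n-4-4(n/4-2)=4$ common apexes remain. This proves the claim. Note that $z^*\ne z'$, because $x'y'z'\notin H$. Consider the two lists of allowed triangles
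\begin{align*}
\mathcal A&=\{x'y'z,\ x'yz',\ xy'z',\ x''y''z',\ x''y'z^*,\ x'y''z^*\},\\
\mathcal B&=\{x'yz,\ xy'z,\ xyz',\ x''y'z',\ x'y''z',\ x'y'z^*,\ x''y''z^*\}.
\end{align*}
If $z^*=z$, delete $x'y'z$ from both lists. In either case the triangles in each list are edge-disjoint, and $\mathcal B$ covers exactly the edges of $T$ and the edges covered by $\mathcal A$. Let $A$ be the union of the triangles in $\mathcal A$. Each of its edges meets $\{x',y',z',x'',y''\}$, as required.
\end{proof}

It remains to put the pieces together.

\begin{proof}[Proof of Theorem \ref{STSthm} and of the first part of Theorem \ref{LSthm}]
Assume $(*)$. Let $N_1$ be given by Lemma \ref{vortex} for $\eps=1/24$, and let $c$ and $w_0$ be given by Theorem \ref{densethm}. Fix an odd integer $w\ge\max\{w_0,N_1,2N_1/c\}$, and let $n$ be large compared with $w$. Take $U\subseteq U_1$ from Lemma \ref{vortex}, and choose $W\subseteq[n]$ with $|W|=w$ and $W\cap U_1=U$. Put $J=K(W)-K(U)$. This graph is balanced; in the Steiner case this is because $|W|$ and $|U|$ are odd.

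For each of the at most $w^3$ triangles $T$ of $K(W)$ in turn, let $A_T$ be given by Lemma \ref{absorber}, where $B$ consists of $U_1\cup W$ and all indices met by the graphs chosen earlier. The graphs $A_T$ are edge-disjoint from each other, from $K(W)$ and from $K(U_1)$. Hence
\[
G=K([n])-J-\bigcup_TA_T
\]
is balanced, contains $K(U_1)$, and misses only a bounded number of edges of $K([n])$. By Lemma \ref{vortex}, $G$ has a packing $\mathcal P$ with leave $L\subseteq K(U)$.

The graph $J\cup L$ is obtained from $K([n])$ by deleting edge-disjoint triangles, namely those of $\mathcal P$ and those that make up the graphs $A_T$. So it is balanced and its number of edges is divisible by $3$. Its complement in $K(W)$ has maximum degree at most $2|U|\le cw$. By Theorem \ref{densethm}, it has a decomposition $\mathcal D$ into triangles, which need not be allowed.

For each $T\in\mathcal D$, decompose $A_T\cup T$ into allowed triangles. For every other triangle $T$ of $K(W)$, decompose $A_T$ into allowed triangles. Together with $\mathcal P$, these triangles cover each edge of $K([n])$ exactly once.
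\end{proof}

\noindent\textbf{Remark.} If a bounded number of pairs may stay uncovered, then the threshold drops to $2/3$. Indeed, Lemma \ref{vortex} with $G=K([n])$ shows that, for odd $n$, every $H$ with $\delta_2(H)\ge(2/3+\eps)n$ has a packing that misses only $O_\eps(1)$ pairs. In the same way, an $(m,m,m)$-array with $m\le(1/3-\eps)n$ is avoided by a partial Latin square with $O_\eps(1)$ empty cells. To see that $2/3$ is best possible, take three classes of sizes about $(1/3+\eps)n$, $n/3$ and $(1/3-\eps)n$, and forbid the triples that lie inside a class. There are $(1/6+\eps^2+o(1))n^2$ pairs inside the classes and each allowed triple covers at most one of them, so at least $(\eps^2-o(1))n^2$ pairs are missed. Our results leave open the case $m=n/4$ of Theorem \ref{LSthm}, the best additive constant in Theorem \ref{STSthm}, and small values of $n$.

\end{document}
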